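\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\F}{\mathcal F}
\newcommand{\Po}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\E}{\mathbf E}
\DeclareMathOperator{\Prob}{\mathbf{Pr}}
\DeclareMathOperator{\sel}{sel}
\DeclareMathOperator{\KL}{KL}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\title{Contention Resolution from Samples under Arbitrary Constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A contention resolution scheme (CRS), or its online version (OCRS), is normally told the probability with which each of $n$ elements is active. A constant number of samples cannot replace this information, even for graphic matroids. For general matroids, polylogarithmically many samples were known to give selectability $\frac14-\eps$.

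We show that logarithmically many samples replace the distribution for \emph{every} downward-closed constraint, with an arbitrarily small loss. If a $c$-selectable scheme exists when the probabilities are known, then a $(c-\eps)$-selectable scheme exists that sees only $O(\eps^{-2}\log(n/\eps))$ samples. This holds offline, in random order, and in any known adversarial order. For $n\ge\mathrm{poly}(1/\eps)$ the bound is tight in both $n$ and $\eps$, already for transversal matroids. When the order is adversarial and unknown, $O(\eps^{-3}\log(n/\eps))$ samples match every greedy or stationary OCRS up to $\eps$. The results are information-theoretic.
\end{abstract}

\section{Introduction}

Contention resolution schemes (CRSs) go back to the work of Chekuri et al.~\cite{CVZ14} on submodular maximization. Their online counterparts (OCRSs), due to Feldman et al.~\cite{FSZ16}, are now a standard route to prophet inequalities, stochastic probing algorithms and posted-price mechanisms.

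The task is the following. Each element of a universe is \emph{active} independently, with probabilities given by a fractionally feasible vector $x$. The scheme must keep a feasible set of active elements, so that each element, when active, is kept with probability at least $c$. The best known schemes rely heavily on $x$.

Fu et al.~\cite{FLT+22} asked what can be done when $x$ is unknown and only a few samples of the active set are available. They found the optimal scheme with no samples for a single item. They also proved that $O(1)$ samples give no constant guarantee for graphic or transversal matroids. Later work obtained selectability $\frac14-\eps$ for matroids from polylogarithmically many samples \cite{FLT+24,FSZ25}, and optimal or asymptotically optimal schemes for uniform matroids \cite{DLN26}. Each of these results adapts a particular scheme to a particular constraint. They leave open whether few samples recover the optimal guarantee on general matroids, and whether they give any guarantee for an arbitrary constraint.

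We answer both questions by a reduction that uses nothing about the constraint except that it is downward-closed. The precise statements require a few definitions.

\subsection{Sample-Based CRS and OCRS}

Let $U=[n]$ with $n\ge2$, and let $\F\subseteq2^U$ be downward-closed. The ex ante feasible solutions form a convex set $\Po\subseteq[0,1]^n$ that contains the $n$ unit vectors. For instance, if all singletons are feasible, $\Po$ may be the convex hull of the indicator vectors of $\F$, or any convex relaxation of it. The random set $R(x)$ contains each $i$ independently with probability $x_i$. We write $S+i$ and $S-i$ for $S\cup\{i\}$ and $S\setminus\{i\}$.

\begin{definition}[\cite{CVZ14,FSZ16}]
A \emph{scheme} is given $x\in\Po$, observes an active set $R$ distributed as $R(x)$, and accepts a subset of $R$ that lies in $\F$. It is \emph{$c$-selectable} if, for all $x\in\Po$, it accepts each $i$ with probability at least $cx_i$.
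\end{definition}

An \emph{offline} scheme sees all of $R$ at once. An online scheme learns the status of one element at a time and decides on it irrevocably. We consider three online models.
\begin{itemize}
\item \emph{Random order}: the order is uniformly random.
\item \emph{Known order}: the order is arbitrary, and the scheme may depend on it. This is the model of \cite{FLT+22}.
\item \emph{Unknown order}: an adversary who knows $x$ and the scheme fixes the order before any randomness is drawn, and does not announce it.
\end{itemize}

\begin{definition}
A \emph{scheme with $s$ samples} knows $\F$ and $\Po$ but not $x$. Before it starts, it receives $s$ independent draws of $R(x)$. We let $\sel(x,i)$ be the probability that it accepts $i$ when the active set is $R(x)+i$. This probability includes the randomness of the samples, and in the unknown order model we take its minimum over orders. The scheme is \emph{$c$-selectable} if $\sel(x,i)\ge c$ for all $x\in\Po$ and $i\in U$.
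\end{definition}

For unknown orders our benchmark is the following notion of Aminian et al.~\cite{ANN26}.

\begin{definition}[\cite{ANN26}]\label{def:stat}
A distribution $\nu$ of a set $A\in\F$ is \emph{stationary for $y$} if
\[
(1-y_i)\,\nu(B+i)\le y_i\,\nu(B)\qquad\text{for all $i$ and all $B\subseteq U-i$.}
\]
Equivalently, $i\in A$ has probability at most $y_i$ given $A-i$. The distribution is \emph{$c$-selectable} if $\nu(i\in A)\ge cy_i$ for all $i$.
\end{definition}

They show that these are exactly the output distributions of \emph{stationary} OCRSs, those whose output distribution is the same in every order. Every greedy OCRS in the sense of \cite{FSZ16} gives such a distribution with no loss (Lemma~\ref{lem:sources}).

To see the difficulty, suppose that $x$ is spread thinly. After $O(\log n)$ samples, most elements have never been seen, and the empirical vector need not lie in $\Po$. The elements that turn out to be active are then mostly ones whose estimated probability is zero. So we cannot simply estimate $x$ and run a known scheme.

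\subsection{Main Results}

Our first main result (Theorem~\ref{thm:main}) says that in the offline, random order and known order models, $O(\eps^{-2}\log(n/\eps))$ samples match \emph{any} scheme up to an additive $\eps$. The optimal selectability need not be known. For example, we come within $\eps$ of the following guarantees.
\begin{itemize}
\item For matroids, the optimal $\frac12$ in known order and $1-\frac1e$ in random order \cite{LS18}.
\item For $q$-matchoids, $\frac1{q+1}$ in known order and $\frac{1-e^{-q}}q$ in random order \cite{MNV26}.
\item For a knapsack, the optimal $\frac1{3+e^{-2}}$ in known order \cite{JMZ22}.
\end{itemize}

The idea is easiest to see in a Bayesian version of the problem, where an adversary draws $x$ and an element $i$ to be tested from a known prior. The posterior mean $y$ of $x$ lies in $\Po$ by convexity, so there is a good scheme for $y$. Two things stop us from using it. The posterior distribution of the active set is not a product distribution, and $x$ may be correlated with $i$. Both effects are limited by a logarithmic budget: the name of $i$ carries only $\log n$ bits, and after a small perturbation the estimate of $x_i$ has only $O(\log(n/\eps))$ binary orders of magnitude to move through. After a random number of samples, one further sample therefore says almost nothing about either. We can then convert the active set, online, into an \emph{exact} copy of $R(y)$ while rarely losing $i$. The vector $y$ may remain far from $x$.

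Our second main result (Theorem~\ref{thm:unknown}) concerns unknown orders. Here the order may be correlated with $x$, which breaks the argument above. A different construction shows that $O(\eps^{-3}\log(n/\eps))$ samples match any stationary or greedy OCRS up to $\eps$. With the schemes of \cite{ANN26}, this gives $\frac{3-\sqrt5}2-\eps$ for bipartite matchings, $\frac13-\eps$ for general matchings and $\frac14-\eps$ for a knapsack. With \cite{MNV26}, it gives $\frac1{q+1}-\eps$ for the intersection of $q$ matroids, and so $\frac12-\eps$ for one matroid.

Finally, we show that $\Omega(\eps^{-2}\log n)$ samples are necessary, even for transversal matroids (Theorem~\ref{thm:lower}). Hence the sample complexity of coming within $\eps$ of the known-distribution optimum, in the worst case over constraints, is $\Theta(\eps^{-2}\log n)$ in the first three models whenever $n\ge\mathrm{poly}(1/\eps)$.

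Our schemes come from the minimax theorem, and we do not claim that they run in polynomial time. For unknown orders, we do not know whether arbitrary non-stationary schemes can be matched, or whether $\eps^{-3}$ can be improved to $\eps^{-2}$.

\subsection{Further Related Works}

The closest results are those for matroids. Fu et al.~\cite{FLT+24} obtained selectability $\frac14-\eps$ from $O_\eps(\log^4n)$ samples. Feldman et al.~\cite{FSZ25} reduced this to $O_\eps(\log\rho\,(\log\log\rho)^2)$, where $\rho$ is the rank; $\Omega(\log\rho)$ samples are needed. Their scheme is explicit, its sample size depends on $\rho$ in place of $n$, and it withstands an almighty adversary. We do not recover these features. Dughmi et al.~\cite{DLN26} study $k$-uniform matroids. They show, among other things, that no constant number of samples attains the \emph{exact} optimum in known order when $k\ge2$.

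Prophet inequalities can need far fewer samples than contention resolution. One sample gives the optimal ratio for a single item \cite{RWW20} and for matroids \cite{ABH+26}. For a single item, constantly many samples come within $\eps$ of the optimal ratio in random order and in free order \cite{CZ24}.

Several of our tools are borrowed. Duality has been used to construct schemes for a known $x$ since \cite{CVZ14,LS18}. Passing to a prior and charging errors to information gained is a method from online learning \cite{RV16,BDKP15}. Lemma~\ref{lem:pin} is a relative of the pinning lemma \cite{Mon08,RT12}, and the filter in Section~\ref{sec:filter} is Marton's sequential coupling \cite{Mar96}. The scheme in Section~\ref{sec:unknown} builds on the simulate-then-replace algorithm of \cite{ANN26}, which needs $x$, and uses the Metropolis rule and entropic matrix scaling \cite{Csi75}. Exchanging simulated data for real data also drives the recent matroid secretary algorithms \cite{Sin26,ABH+26}. Our lower bound modifies the transversal matroid of \cite{FLT+22}.

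\section{A Sample-Based Scheme for Every Constraint}\label{sec:known}

This section proves the following theorem.

\begin{theorem}\label{thm:main}
Consider the offline, random order or known order model. Suppose that $(\F,\Po)$ has a $c$-selectable scheme that knows $x$. Then for every $\eps\in(0,1)$ it has a $(c-\eps)$-selectable scheme, in the same model, with
$\lceil18\,\eps^{-2}\ln(4n^2/\eps)\rceil$ samples.
\end{theorem}

The proof has three steps.
\begin{itemize}
\item We reduce to a Bayesian problem in which all probabilities are bounded away from $0$ and $1$.
\item We show that, after a random number of samples, three predictions of the next sample nearly agree.
\item We use this agreement to convert the active set into a product distribution with known marginals.
\end{itemize}

Throughout, $\|\cdot\|$ denotes total variation distance, and
\[
\gamma=\frac\eps4,\qquad \eta=\frac\gamma n,\qquad \Po^+=\{(1-\gamma)x+\eta\one: x\in\Po\}.
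\]
The set $\Po^+$ is convex. It is contained in $\Po$, because $\frac1n\one\in\Po$. All coordinates of its points lie in $[\eta,1)$.

\subsection{Reduction to a Bayesian Problem}\label{sec:bayes}

\begin{lemma}\label{lem:bayes}
Fix any of the four models. Suppose that for every finitely supported distribution of a pair $(X,I)\in\Po^+\times U$, some scheme with $s$ samples has $\E[\sel(X,I)]\ge v$. Then some scheme with $s$ samples is $(v-2\gamma)$-selectable on $\Po$.
\end{lemma}

\begin{proof}
For any scheme, coupling the samples and the active set gives
\[
|\sel(x,i)-\sel(x',i)|\le(s+1)\sum_j|x_j-x'_j|.
\]
Let $\mathcal N\subseteq\Po^+$ be a finite $\frac{\gamma}{2(s+1)}$-net of $\Po^+$ in the $\ell_1$ norm. Consider the vectors indexed by $\mathcal N\times U$ that are bounded above, coordinatewise, by the function $\sel$ of some scheme. They form a convex set, since we may randomize between schemes. By the hypothesis and the minimax theorem, some scheme $\pi$ has $\sel\ge v-\gamma/2$ on $\mathcal N\times U$. It therefore has $\sel\ge v-\gamma$ on $\Po^+\times U$.

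Now let $x\in\Po$. In the samples and in the active set, independently report each active element as active with probability $1-\gamma+\eta$, and each inactive element as active with probability $\eta$. The reported sets are distributed as $R((1-\gamma)x+\eta\one)$. Run $\pi$ on them, and accept those of its choices that are truly active. The output is feasible because $\F$ is downward-closed. An active element is reported active with probability at least $1-\gamma$, so the selectability is at least $v-2\gamma$.
\end{proof}

From now on we fix a finitely supported distribution of $(X,I)\in\Po^+\times U$. Given integers $k,T\ge1$, we group the samples into \emph{batches} of $k$ independent draws of $R(X)$. Choose $\tau$ uniformly from $\{0,\dots,T-1\}$. The \emph{training data} $D$ consists of $\tau$ and the first $\tau$ batches. Let $G=(G_1,\dots,G_k)$ denote one further batch.

Conditional on $D=d$, define
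\[
y=\E[X\mid D=d]\in\Po^+,\qquad \omega_i=\Prob[I=i\mid D=d],
\]
and the following three distributions of $G$:
\begin{align*}
\mu(g)&=\Prob[G=g\mid D=d],\\
\mu^i(g)&=\Prob[G=g\mid D=d,\ I=i],\\
\hat\mu^i(g)&=\E\bigl[X_i\,\one\{G=g\}\mid D=d\bigr]\big/y_i .
\end{align*}
The first is the scheme's prediction of $G$. The second is the true distribution when $i$ is the tested element; we need it only when $\omega_i>0$. The third is the scheme's prediction after it sees that $i$ is active in an independent draw of $R(X)$. Let
\[
\delta_i=\|\hat\mu^i-\mu\|,\qquad \delta'_i=\|\mu^i-\hat\mu^i\|.
\]
All these quantities depend on $d$, which we omit from the notation.

\begin{lemma}\label{lem:pin}
Let $\delta=\sqrt{\ln(n/\eta)/(2T)}$. Then $\E[\delta_I]\le2\delta$ and $\E[\delta'_I]\le\delta$, where the expectations are over $(D,I)$.
\end{lemma}

We prove this lemma at the end of the section. To apply it, we analyze our schemes in the \emph{reference experiment} for $d$. This experiment draws $X$ from its distribution given $D=d$, ignores $I$, and draws all further sets independently as $R(X)$.

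\subsection{The Filter}\label{sec:filter}

Suppose that a random bit has mean $u$ and we want one of mean $v$. To \emph{rebias it from $u$ to $v$}, we keep a $1$ with probability $\min\{1,v/u\}$, and turn a $0$ into a $1$ with probability $(v-u)^+/(1-u)$. The new bit has mean $v$, and both bits equal $1$ with probability $\min\{u,v\}$.

\begin{definition}
Given $d$, the \emph{filter} processes a set $R$ one element at a time. When it reaches $i$, it computes the probability $u_i$ that $i\in R$ in the reference experiment, given the statuses of the earlier elements. It rebiases $\one\{i\in R\}$ from $u_i$ to $y_i$, and puts $i$ into $\tilde R$ if the result is $1$.
\end{definition}

\begin{lemma}\label{lem:filter}
Fix $d$ and an order, and apply the filter to $R=G_1$ in the reference experiment. Then $\tilde R$ is distributed as $R(y)$, and $\Prob[i\in\tilde R\setminus R]\le\delta_iy_i$ for all $i$.
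\end{lemma}

\begin{proof}
Let $H$ be the part of $R$ that precedes $i$. Given $H$ and the filter's earlier coins, $i\in R$ has probability $u_i$, so $i\in\tilde R$ has probability $y_i$. This proves the first claim.

Given $X$, the status of $i$ is independent of $H$. Hence $u_i=\E[X_i\mid H]$. It follows that the distribution of $H$ under $\hat\mu^i$ has density $u_i/y_i$ with respect to its distribution under $\mu$. The distance between these two distributions of $H$ is thus $\E[(1-u_i/y_i)^+]$, and it is at most $\delta_i$. Therefore
\[
\Prob[i\in\tilde R\setminus R]=\E[(y_i-u_i)^+]\le\delta_iy_i.\qedhere
\]
\end{proof}

\subsection{Analysis of Selectability}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $k=1$ and $T=\lceil18\eps^{-2}\ln(4n^2/\eps)\rceil$, so that $\delta\le\eps/6$. The active set $R$ plays the role of the batch $G$.

Our Bayesian scheme reads $D$ and computes $y$. It filters $R$ in the order of arrival, or in the order $1,\dots,n$ in the offline model. It passes $\tilde R$ to the given $c$-selectable scheme for $y$, and accepts those of that scheme's choices that lie in $R$. The filter is online, and the output is feasible.

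Fix $d$ and consider the reference experiment. By Lemma~\ref{lem:filter}, $\tilde R$ is distributed as $R(y)$ for every order. In particular, it is independent of the order in the random order model. The given scheme thus chooses $i$ with probability at least $cy_i$, and
\begin{equation}\label{eq:ref}
\Prob[i\text{ is accepted}]\ge cy_i-\Prob[i\in\tilde R\setminus R]\ge(c-\delta_i)\,y_i .
\end{equation}

Let $f_i(S)\in[0,1]$ be the probability that our scheme, given $d$, accepts $i$ when the active set is $S+i$. This depends only on $S-i$. Given $X$, the status of $i$ is independent of $R-i$, so the left side of \eqref{eq:ref} equals
\[
\E[X_if_i(R)]=y_i\E_{\hat\mu^i}[f_i].
\]
Hence $\E_{\hat\mu^i}[f_i]\ge c-\delta_i$, and so $\E_{\mu^i}[f_i]\ge c-\delta_i-\delta'_i$. Averaging over $(D,I)$ and applying Lemma~\ref{lem:pin},
\[
\E[\sel(X,I)]=\E\bigl[\E_{\mu^I}[f_I]\bigr]\ge c-3\delta\ge c-\frac\eps2 .
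\]
Lemma~\ref{lem:bayes} loses a further $2\gamma=\eps/2$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pin}]
Fix $i$ with $q_i=\Prob[I=i]>0$, and consider three priors on $X$. The first is its marginal $Q$. The second is its distribution $Q^i$ given $I=i$. The third is $\hat Q^i(x)=Q(x)x_i/\E[X_i]$. Under these priors, the distribution of the next batch given the earlier ones is $\mu$, $\mu^i$ and $\hat\mu^i$, respectively.

We have $Q^i\le Q/q_i$ pointwise. Since $\eta\le X_i\le1$, we also have $Q\le\hat Q^i/\eta$. Hence both $\KL(Q^i\,\|\,Q)$ and $\KL(Q^i\,\|\,\hat Q^i)$ are at most $\ln\frac1{q_i\eta}$. By data processing, the same bounds hold for the induced distributions of $T$ batches. As $\tau$ is uniform, the chain rule for relative entropy gives
\[
\E\bigl[\KL(\mu^i\,\|\,\mu)\mid I=i\bigr]\le\frac1T\ln\frac1{q_i\eta},
\qquad
\E\bigl[\KL(\mu^i\,\|\,\hat\mu^i)\mid I=i\bigr]\le\frac1T\ln\frac1{q_i\eta}.
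\]
Average over $i$, using $\sum_iq_i\ln(1/q_i)\le\ln n$. By the inequalities of Pinsker and Jensen, $\E\|\mu^I-\mu\|\le\delta$ and $\E\|\mu^I-\hat\mu^I\|\le\delta$. The triangle inequality then gives $\E[\delta_I]\le2\delta$.
\end{proof}

\section{A Sample-Based OCRS for Unknown Arrival Orders}\label{sec:unknown}

An unknown order may encode information about $x$ that the samples do not reveal, and the filter's predictions can then be wrong. In this section we build a scheme whose selectability does not depend on the order, whatever $x$ is.

\begin{theorem}\label{thm:unknown}
Suppose that every $y\in\Po\cap(0,1)^n$ has a $c$-selectable stationary distribution. Then for every $\eps\in(0,1)$ there is a $(c-\eps)$-selectable scheme for unknown order with $O(\eps^{-3}\log(n/\eps))$ samples.
\end{theorem}

The scheme keeps a batch $G$ and a tentative solution $A$, drawn from a kernel $K(\cdot\mid G)$. As elements arrive, it swaps their true statuses into $G$ and updates $A$. We proceed as follows.
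\begin{itemize}
\item We choose $K$ so that $A$ has the desired stationary distribution, and so that $K$ has a product form.
\item We give an update rule that preserves the distribution of $(G,A)$ for every $x$.
\item We use the product form to show that the update accepts each element with nearly the desired probability.
\end{itemize}

\subsection{The Scheme}

We work in the Bayesian setting of Section~\ref{sec:bayes}, with
\[
k=\lceil24/\eps\rceil,\qquad T=\lceil200\,\eps^{-2}\ln(4n^2/\eps)\rceil .
\]
Then $\delta\le\eps/20$, and $D$ and $G$ together use at most $kT$ samples. Fix $D=d$, and let $\nu$ be a $c$-selectable stationary distribution for $y$. Its support is downward-closed, because $y_i<1$ for all $i$. For a batch $G$, let $N_i$ be the number of sets $G_j$ that contain $i$.

\begin{lemma}\label{lem:kernel}
There is a kernel of the form
\begin{equation}\label{eq:kernel}
K(A\mid G)\ \propto\ h(A)\prod_{i\in A}g_i(N_i),
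\end{equation}
where $h\ge0$ has the same support as $\nu$, and
\[
0<g_i(0)\le\frac1k,\qquad g_i(m)=\frac m{k+1-m}\quad(1\le m\le k),
\]
with the following property. If $G\sim\mu$ and $A\sim K(\cdot\mid G)$, then $A\sim\nu$, and the probabilities $\phi_i=\Prob[i\in A,\ N_i=0]$ satisfy
\begin{equation}\label{eq:phi}
\sum_i\omega_i\frac{\phi_i}{y_i}\le\sum_i\omega_i\delta_i+\frac1k .
\end{equation}
\end{lemma}

\begin{proof}
For a coupling $\lambda$ of $\mu$ and $\nu$, let $\Phi(\lambda)$ denote the left side of \eqref{eq:phi}.

We first find a coupling $\lambda_0$ with $\Phi(\lambda_0)\le\sum_i\omega_i\delta_i$. Filter $G_1$ in the order $1,\dots,n$ to obtain $\tilde R$, which is distributed as $R(y)$. Then build $A\subseteq\tilde R$ in the same order: if $i\in\tilde R$, add it with probability $\nu(i\in A\mid A\cap[i-1])/y_i$. This ratio is at most $1$ by stationarity, and the resulting set has distribution $\nu$. If $i\in A$ and $N_i=0$, then $i\in\tilde R\setminus G_1$. Lemma~\ref{lem:filter} now gives the bound on $\Phi(\lambda_0)$.

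Next, for $\beta>0$, set $g_i(0)=\frac1k\exp(-\beta\omega_i/y_i)$. Let $\lambda$ be a coupling that minimizes
\[
J(\lambda)=\KL(\lambda\,\|\,\mu\otimes\nu)-\E_\lambda\Bigl[\sum_{i\in A}\ln g_i(N_i)\Bigr].
\]
Every coupling satisfies $|J-\beta\Phi|\le C$ for $C=n\ln2+n\ln k$. Hence $\Phi(\lambda)\le\Phi(\lambda_0)+2C/\beta$, and $\beta=2Ck$ gives \eqref{eq:phi}.

The derivative of $t\ln t$ tends to $-\infty$ as $t\to0$. So $\lambda$ is positive wherever $\mu\otimes\nu$ is, since otherwise moving toward $\mu\otimes\nu$ would decrease $J$. The Lagrange conditions for the two marginal constraints therefore give
\[
\lambda(G,A)=u(G)\,h(A)\prod_{i\in A}g_i(N_i)
\]
for positive functions $u$ and $h$ on the supports of $\mu$ and $\nu$. Every batch lies in the support of $\mu$. We set $h=0$ outside the support of $\nu$, and take $K$ to be the distribution of $A$ given $G$ under $\lambda$.
\end{proof}

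For $B\subseteq U-i$ in the support of $\nu$, define
\[
K_i(B\mid G)=K(B\mid G)+K(B+i\mid G),\qquad p_i(B,G)=\frac{K(B+i\mid G)}{K_i(B\mid G)}.
\]
Thus $K_i(\cdot\mid G)$ is the distribution of $A-i$, and $p_i$ is the probability that $i\in A$ given $A-i$.

\begin{definition}\label{def:swap}
The \emph{Swap} scheme starts with a fresh batch $G$ and draws $A\sim K(\cdot\mid G)$. When $i$ arrives, let $r=1$ if it is active and $r=0$ otherwise, and let $B=A-i$.
\begin{enumerate}
\item Choose $j\in[k]$ uniformly. Let $G'$ be $G$ with the status of $i$ in $G_j$ replaced by $r$. With probability $\min\{1,K_i(B\mid G')/K_i(B\mid G)\}$, replace $G$ by $G'$.
\item Using the current $G$, let $b=\one\{i\in G_j\}$. Rebias $b$ from $N_i/k$ to $p_i(B,G)$, obtaining a bit $a$. Set $A=B+i$ if $a=1$, and $A=B$ otherwise.
\item Accept $i$ if $a=r=1$.
\end{enumerate}
\end{definition}

The set $A$ always lies in the support of $\nu$. An accepted element is never removed from $A$, so the output is feasible.

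\subsection{Analysis of Selectability}

\begin{lemma}\label{lem:inv}
Fix $d$, any vector $x$, and any order. Let $P_x$ be the distribution of a batch of draws of $R(x)$. Before and after each arrival, $(G,A)$ has distribution $P_x(G)K(A\mid G)$. After step~1, $(G,j,B)$ has distribution $P_x(G)\cdot\frac1k\cdot K_i(B\mid G)$.
\end{lemma}

\begin{proof}
We use induction over the arrivals. The bit $r$ is independent of the current state and has mean $x_i$. Fix $j$ and $B$. Let $G^0$ and $G^1$ be batches that differ only in that $i\notin G^0_j$ and $i\in G^1_j$. Write $M=\min\{K_i(B\mid G^0),K_i(B\mid G^1)\}$.

Step~1 moves probability mass $\frac1kP_x(G^0)\,x_i\,M$ from $(G^0,j,B)$ to $(G^1,j,B)$. It moves $\frac1kP_x(G^1)(1-x_i)M$ in the other direction. These amounts are equal, so step~1 preserves the distribution of $(G,j,B)$.

In particular, after step~1 the index $j$ is uniform given $(G,B)$. So $b$ has conditional mean $N_i/k$, and $a$ has conditional mean $p_i(B,G)$. This restores $A\sim K(\cdot\mid G)$.
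\end{proof}

Let $f_i(G)$ be the probability that one update accepts $i$ when $r=1$, starting from the batch $G$ and $A\sim K(\cdot\mid G)$. By Lemma~\ref{lem:inv}, given $d$, an active $i$ is accepted with probability $\E_{P_x}[f_i]$ \emph{in every order}. It remains to study a single update.

\begin{lemma}\label{lem:step}
For every $i$, we have $\E_{\hat\mu^i}[f_i]\ge c-\phi_i/y_i-\delta_i-5/k$.
\end{lemma}

We first deduce the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:unknown}]
By Lemma~\ref{lem:step} and \eqref{eq:phi}, for every $d$,
\[
\sum_i\omega_i\E_{\mu^i}[f_i]\ge c-\sum_i\omega_i(2\delta_i+\delta'_i)-\frac6k .
\]
The expectation of the left side over $D$ is $\E[\sel(X,I)]$. By Lemma~\ref{lem:pin}, this is at least $c-5\delta-6/k\ge c-\eps/2$. Lemma~\ref{lem:bayes} completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
Run one update for $i$ in the reference experiment. That is, draw $X$ given $D=d$, a batch $G\sim P_X$, a set $A\sim K(\cdot\mid G)$, and a bit $r$ of mean $X_i$. Given $r=1$, the initial batch has distribution $\hat\mu^i$. Hence
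\begin{equation}\label{eq:acc}
\Prob[a=r=1]=y_i\E_{\hat\mu^i}[f_i].
\end{equation}
Lemma~\ref{lem:inv} applies for each value of $X$. So, both before and after the update, $(G,A)$ has the joint distribution described in Lemma~\ref{lem:kernel}.

\paragraph{The swap rarely fails.} We claim that
\begin{equation}\label{eq:swap}
\Prob[r=0,\,b=1]=\Prob[r=1,\,b=0]\le\frac{2y_i}k .
\end{equation}
The equality holds because $r$ and $b$ both have mean $y_i$. For the inequality, let $G$ denote the initial batch and let $m=N_i$. The event $\{r=1,b=0\}$ requires $r=1$, $i\notin G_j$, and a rejected swap. Given $(G,j,r)$, the swap is rejected with probability $\|K_i(\cdot\mid G)-K_i(\cdot\mid G')\|$.

Fix the counts of all elements other than $i$. By \eqref{eq:kernel}, the probability that $i\in A$ is
\[
w(m)=\frac{\theta g_i(m)}{1+\theta g_i(m)}
\]
for some $\theta\ge0$ that does not depend on $m$. The distributions of $A-i$ given $i\in A$ and given $i\notin A$ do not depend on $m$ either. Since $g_i$ is nondecreasing, for $0\le m\le k-1$ the rejection probability is at most
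\[
w(m+1)-w(m)\le w(m+1)\Bigl(1-\frac{g_i(m)}{g_i(m+1)}\Bigr)\le\frac{w(m+1)}{m+1}+\frac1{k+1-m}.
\]
The last inequality is immediate for $m=0$. For $m\ge1$ it follows from $\frac{g_i(m)}{g_i(m+1)}=\frac m{m+1}\cdot\frac{k-m}{k+1-m}$.

We bound the two terms on the event $\{r=1,\ i\notin G_j\}$. The pair $(G',j)$ has the same distribution as $(G,j)$. Writing $N'_i$ for the count in $G'$, the first term therefore contributes at most
\[
\E\Bigl[\one\{i\in G'_j\}\frac{K(i\in A\mid G')}{N'_i}\Bigr]\le\frac{\nu(i\in A)}k\le\frac{y_i}k .
\]
The second contributes
\[
\E\Bigl[r\cdot\frac{k-N_i}k\cdot\frac1{k+1-N_i}\Bigr]\le\frac{y_i}k .
\]
This proves \eqref{eq:swap}.

\paragraph{Rebiasing rarely creates a $1$.} From now on, $G$ and $N_i$ refer to the batch after step~1, and $p=p_i(B,G)$. By the definition of rebiasing,
\begin{equation}\label{eq:ab}
\Prob[a=b=1]=\E[\min\{p,N_i/k\}]=\nu(i\in A)-\E[(p-N_i/k)^+].
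\end{equation}
Let $\cH=\{B:h(B+i)>h(B)\}$. By \eqref{eq:kernel}, when $N_i\ge1$,
\[
\frac p{1-p}=\frac{h(B+i)}{h(B)}\cdot\frac{N_i}{k+1-N_i}.
\]
So $p\ge N_i/(k+1)$ whenever $B\in\cH$, while $p\le N_i/(k+1)$ whenever $B\notin\cH$ and $N_i\ge1$. Consequently
\begin{equation}\label{eq:pointwise}
(p-N_i/k)^+\le p\,\one\{N_i=0\}+\Bigl(p-\frac{N_i}{k+1}\Bigr)\one\{B\in\cH\}.
\end{equation}
The first term on the right has mean $\phi_i$. By stationarity of $\nu$,
\[
\E[p\,\one\{B\in\cH\}]=\nu(i\in A,\ A-i\in\cH)\le y_i\Prob[B\in\cH].
\]
On the other hand,
\begin{align*}
\E\Bigl[\frac{N_i}{k+1}\one\{B\in\cH\}\Bigr]
&\ge\Prob[b=1,\ B\in\cH]-\frac{y_i}k\\
&\ge\Prob[r=1,\ B\in\cH]-\frac{3y_i}k\\
&\ge y_i\bigl(\Prob[B\in\cH]-\delta_i\bigr)-\frac{3y_i}k .
\end{align*}
The first line uses $\E[b\mid G,B]=N_i/k$ and $\E[N_i]=ky_i$. The second uses \eqref{eq:swap}. The third holds because $B$ is drawn from $K_i$ at the initial batch, and conditioning on $r=1$ changes the distribution of that batch from $\mu$ to $\hat\mu^i$.

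Taking expectations in \eqref{eq:pointwise} now gives $\E[(p-N_i/k)^+]\le\phi_i+y_i(\delta_i+3/k)$. Together with \eqref{eq:swap} and \eqref{eq:ab},
\[
\Prob[a=r=1]\ge\Prob[a=b=1]-\Prob[r=0,\,b=1]\ge cy_i-\phi_i-y_i(\delta_i+5/k).
\]
The lemma follows from \eqref{eq:acc}.
\end{proof}

\subsection{Greedy Schemes and Matroid Intersections}

We record two sources of stationary distributions, in addition to those constructed in \cite{ANN26}.

A $c$-selectable \emph{greedy} OCRS \cite{FSZ16} for $y$ is a random nonempty downward-closed family $\F'\subseteq\F$ in which each $i$ is \emph{safe} with probability at least $c$. Here $i$ is safe if $S+i\in\F'$ for every $S\in\F'$ with $S\subseteq R(y)$.

We also use the following result of MacRury et al.~\cite[Section~3]{MNV26}. Let $\F$ be the intersection of $q$ matroids, let $y>0$ lie in all $q$ matroid polytopes, and let $v\ge0$ be a weight vector. Then there are a nonempty downward-closed family $\F'\subseteq\F$ and prices $0\le t_i\le v_i$ such that the surpluses $\sigma_i=(v_i-t_i)y_i$ satisfy
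\begin{equation}\label{eq:mnv}
\sum_iv_iy_i\le(q+1)\sum_i\sigma_i,\qquad
\sum_{i:\,A+i\notin\F'}\sigma_i\le\sum_{i\in A}t_i\quad\text{for all }A\in\F'.
\end{equation}

\begin{lemma}\label{lem:sources}
Let $y\in(0,1)^n$. If $y$ has a $c$-selectable greedy OCRS, then it has a $c$-selectable stationary distribution. If $\F$ is the intersection of $q$ matroids and $y$ lies in their polytopes, then $y$ has a $\frac1{q+1}$-selectable stationary distribution.
\end{lemma}

\begin{proof}
For a nonempty downward-closed $\F'$, let $A$ be $R(y)$ conditioned on lying in $\F'$. Given $A-i$, the element $i$ is in $A$ with probability $y_i\one\{A+i\in\F'\}$. So this distribution is stationary, and $\Prob[i\in A]=y_i\Prob[A+i\in\F']$. Mixtures of stationary distributions are stationary, since the condition in Definition~\ref{def:stat} is linear.

For the first claim, fix $\F'$. The events that $i$ is safe and that $R(y)\in\F'$ are both decreasing. By Harris's inequality, $\Prob[A+i\in\F']\ge\Prob[i\text{ is safe}]$. Averaging over $\F'$ proves the claim.

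For the second, take the family $\F'$ from \eqref{eq:mnv}. Then
\[
\E\Bigl[\sum_{i\in A}v_i\Bigr]=\sum_i\sigma_i\Prob[A+i\in\F']+\E\Bigl[\sum_{i\in A}t_i\Bigr]\ge\sum_i\sigma_i\ge\frac1{q+1}\sum_iv_iy_i .
\]
Such a distribution exists for every $v\ge0$, and the stationary distributions form a polytope. The claim follows from the minimax theorem.
\end{proof}

\section{Non-existence of Near-Optimal Schemes with Fewer Samples}\label{sec:lower}

When $x$ is known, every matroid has a $(1-\frac1e)$-selectable scheme offline and in random order, and a $\frac12$-selectable scheme in known order \cite{CVZ14,LS18}. We show that approaching these values takes as many samples as Theorem~\ref{thm:main} uses, up to a constant factor.

\begin{theorem}\label{thm:lower}
Let $0<\eps\le\frac1{16}$, $m=\lceil1/\eps\rceil$, and let $N\ge\eps^{-8}$ be an integer. There is a transversal matroid on $n=Nm$ elements with the following property. If a scheme with $s$ samples is $(1-\frac1e-\eps)$-selectable offline or in random order, or $(\frac12-\eps)$-selectable in known order, then
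\[
s+1\ge\frac{\ln n}{2048\,\eps^2}.
\]
\end{theorem}

\begin{proof}
Split the elements into groups $L_1,\dots,L_N$ of size $m$. In the bipartite graph that defines the matroid, each group has one private neighbor, and one further neighbor is shared by all elements. An independent set thus has at most one element from each group, except that one group may contribute two. Let $Y_t$ be the event that the scheme accepts two elements of $L_t$. These events are disjoint.

Let $z$ be the vector with all coordinates $1/m$. There is a group $t$ with $\Prob_z[Y_t]\le1/N$. Put $\theta=16\eps\le1$, and obtain $x$ from $z$ by raising the coordinates in $L_t$ to $(1+\theta)/m$.

The vector $x$ lies in the matroid polytope. Indeed, suppose that $S$ meets $u$ groups. Either $S$ is independent, or it has rank $u+1\ge u+\theta\ge\sum_{i\in S}x_i$. We show that $\Prob_x[Y_t]\ge\eps^2$, and then that this requires many samples.

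\paragraph{Offline and random order.} The expected number of elements accepted from $L_t$ is at least $(1-\frac1e-\eps)(1+\theta)$. It is also at most
\[
1-\Bigl(1-\frac{1+\theta}m\Bigr)^m+\Prob_x[Y_t]\le1-\frac{1-\theta}e+\frac1m+\Prob_x[Y_t].
\]
Here we used $(1-a/m)^m\ge e^{-a}(1-a^2/m)\ge e^{-a}-1/m$ for $0\le a\le2$. Comparing the two bounds gives $\Prob_x[Y_t]\ge(1-\frac2e)\theta-3\eps\ge\eps$.

\paragraph{Known order.} Let $\ell$ be the last element of $L_t$ to arrive, and let $W$ be the number of other elements accepted from $L_t$. Then
\[
\E[W]\ge\Bigl(\frac12-\eps\Bigr)(1+\theta)\Bigl(1-\frac1m\Bigr)\ge\frac12+5\eps .
\]
Since $W\le\one\{W\ge1\}+\one_{Y_t}$, we have $\Prob_x[W=0]\le\frac12-5\eps+\Prob_x[Y_t]$. If $\ell$ is accepted, then $W=0$ or $Y_t$ occurs. The status of $\ell$ is independent of $W$, and $x_\ell\ge1/m$. Therefore
\[
\frac12-\eps\le\Prob_x[\ell\text{ is accepted}\mid\ell\text{ is active}]\le\Prob_x[W=0]+m\Prob_x[Y_t].
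\]
It follows that $\Prob_x[Y_t]\ge4\eps/(m+1)\ge\eps^2$.

\paragraph{Distinguishing $x$ from $z$.} The samples and the active set consist of independent bits, and only $m(s+1)$ of them have different distributions under $x$ and $z$. The likelihood ratio $\Lambda$ of $x$ to $z$ thus satisfies
\[
\E_z[\Lambda^2]=\Bigl(1+\frac{\theta^2}{m-1}\Bigr)^{m(s+1)}\le\exp\bigl(2\theta^2(s+1)\bigr).
\]
By the Cauchy--Schwarz inequality,
\[
\eps^4\le\Prob_x[Y_t]^2\le\Prob_z[Y_t]\,\E_z[\Lambda^2]\le\frac1N\exp\bigl(512\,\eps^2(s+1)\bigr).
\]
Finally, $N\eps^4\ge N^{1/2}\ge n^{1/4}$. Taking logarithms proves the theorem.
\end{proof}

\end{document}
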